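\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Free Entropy Dimension and Changes of Scale.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the non-microstates free entropy dimension $\delta^*$ of an
$n$-tuple is not determined by the algebra that the tuple generates.
Multiplying some of the variables by a constant can move $\delta^*$ from below
$1+\varepsilon$ to above $n-4-\varepsilon$. The examples are Connes-embeddable
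and have microstates dimension below $1+\varepsilon$. The inequalities
$\dim H_0\le\delta^*\le\delta^\star\le\Delta$, which are equalities for group
algebras, can all be strict at once, with arbitrarily large gaps.

We also extend Shlyakhtenko's approximation theorem for unbounded dual systems
from self-adjoint to arbitrary closable operators. This identifies $\dim H_0$
with the free Stein dimension.
\end{abstract}

\section*{Introduction.}

Voiculescu's free entropy dimension has a microstates version $\delta_0$
\cite{V2,V3}, and non-microstates versions $\delta^*$ and $\delta^\star$ built
from free Fisher information \cite{V5,CS}. The latter two lie between the
dimensions of two spaces of derivations \cite{Sq,CS}:
\begin{equation}\label{eq:chain}
\dim H_0\le\delta^*\le\delta^\star\le\Delta .
\end{equation}
In \cite{Sh}, Shlyakhtenko proved that $H_0$, which is defined using
commutators with bounded operators, does not grow if unbounded self-adjoint
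operators are allowed. From this he obtained equality throughout
(\ref{eq:chain}) for generators of a group algebra, a result of \cite{MS}. He
also obtained equality for generators of a finite-dimensional algebra, where
the common value is $\delta_0$.

This note determines how far these results extend. We first show that
self-adjointness is not needed: closability suffices
(Theorem~\ref{thm:closable}). It follows that $\dim H_0$ is always equal to the
free Stein dimension of Charlesworth and Nelson \cite{CN1,CN2}.

One would then like to have equality in (\ref{eq:chain}) for every tuple, and
$\delta_0=\delta^*$ whenever microstates exist. Our main result,
Theorem~\ref{thm:main}, disproves both statements. Given
$1\le\rho_1\le\rho_2\le\rho_3$, with $\rho_2$ and $\rho_3$ integers, we find
Connes-embeddable tuples for which
\[
(\delta_0,\ \dim H_0,\ \delta^*,\ \delta^\star,\ \Delta)
\quad\text{is arbitrarily close to}\quad (1,1,\rho_1,\rho_2,\rho_3).
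\]
Moreover, rescaling some of the variables brings $\delta^*$ and $\delta^\star$
down close to $1$. So neither is an invariant of the generated algebra, or even
of the linear span of the variables.

The closest earlier results are recent. OpenAI proved that the free group
factors are isomorphic \cite{O1}, and Shlyakhtenko proved the corresponding
statement for semicircular $C^*$-algebras \cite{S26}. Thus free entropy
dimension is neither a von Neumann nor a $C^*$-algebra invariant. These results
leave open its dependence on the generators of a fixed polynomial algebra, and
the comparison of its different versions. OpenAI also found a tuple with
$-\infty<\chi<\chi^*$ \cite{O2}; see Jekel \cite{Je} for a variant. A tuple of
finite entropy has maximal dimension, so these examples do not separate
$\delta_0$ from $\delta^*$.

As in \cite{O2,Je}, we bound Fisher information by integrating by parts to high
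order. Our bound comes from an induction on the degree of a test polynomial, in
the spirit of low-degree estimates in statistics \cite{SW}, rather than from
cumulants. The derivations we use come from almost invariant functions on
groups, as in \cite{MS}. Subgroups of large rank in a free group already
underlie the counterexample to semi-continuity in \cite{Sh}. The device of
storing generators in small corners is borrowed from the construction of
interpolated free group factors \cite{Dy}.

\section{Closable Dual Systems.}

\subsection{The spaces $H_0$ and $H_2$.}

Let $X=(X_1,\dots,X_n)$ be self-adjoint generators of a tracial von Neumann
algebra $(M,\tau)$. We identify the space $HS$ of Hilbert--Schmidt operators on
$L^2(M)$ with $L^2(M)\otimes L^2(M)$, so that the projection $P_1$ onto $\C1$
becomes $1\otimes1$. Dimensions are taken over $M\bar\otimes M^o$. Following
\cite{Sh}, put
\[
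H_0=\cl\{T\in HS^n:\ T_j=[Y,X_j]\text{ for all $j$, for some }Y\in B(L^2(M))\},
\]
where the closure is in Hilbert--Schmidt norm. Let $H_2\subset HS^n$ consist of
the weak operator limits of tuples $([Y,X_j])_j$ with $Y\in HS$. Then
$\Delta(X)=\dim H_2$ \cite{CS}. Every $T\in H_2$ is the tuple of values
$\partial_T(X_j)=T_j$ of a derivation $\partial_T:\C\langle X\rangle\to HS$.
Clearly $\dim H_0$ and $\Delta$ are unchanged if the $X_j$ are multiplied by
non-zero real numbers.

\subsection{Approximation by bounded operators.}

\begin{theorem}\label{thm:closable}
Let $Y$ be a densely defined closable operator on $L^2(M)$ whose domain is
invariant under $X_1,\dots,X_n$. Suppose that $[Y,X_j]=T_j$ on this domain,
with $T\in HS^n$. Then $T\in H_0$.
\end{theorem}

\begin{proof}
We may replace $Y$ by its closure. Taking adjoints shows that $X_j$ preserves
the domain of $Y^*$, on which $[Y^*,X_j]=-T_j^*$. Put
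\[
A=\begin{pmatrix}0&Y^*\\Y&0\end{pmatrix},\qquad
\hat X_j=\begin{pmatrix}X_j&0\\0&X_j\end{pmatrix},\qquad
\hat T_j=\begin{pmatrix}0&-T_j^*\\T_j&0\end{pmatrix}.
\]
Then $A$ is self-adjoint, $\hat X_j$ preserves its domain, and
$[A,\hat X_j]=\hat T_j$. For $s>0$ the resolvents $R_\pm=(1\pm isA)^{-1}$
satisfy $[R_\pm,\hat X_j]=\mp isR_\pm\hat T_jR_\pm$. Hence the bounded operator
$A_s=(R_--R_+)/2is$ satisfies
\[
[A_s,\hat X_j]=\tfrac12\bigl(R_-\hat T_jR_-+R_+\hat T_jR_+\bigr).
\]
As $s\to0$, the contractions $R_\pm$ tend to $1$ $*$-strongly, so the right
side tends to $\hat T_j$ in Hilbert--Schmidt norm. Now take lower left corners.
\end{proof}

The free Stein dimension $\sigma(X)$ is the dimension of the closure of the set
of $T$ for which $\partial_T$ is well defined and $\partial_T^*(P_1)$ exists
\cite{CN2}.

\begin{corollary}
This closure is $H_0$. In particular, $\sigma(X)=\dim H_0$.
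\end{corollary}

\begin{proof}
If $T_j=[Y,X_j]$ with $Y$ bounded, then $Q\mapsto\langle[Y,Q]1,1\rangle$ is
bounded for $\|\cdot\|_2$, so $\partial_T^*(P_1)$ exists. Conversely, if
$\partial_T^*(P_1)$ exists, then by \cite[Theorem 1]{Sh} the operator
$Y(Q)=\partial_T(Q)1$ on $\C\langle X\rangle$ is closable and $[Y,X_j]=T_j$.
Apply Theorem~\ref{thm:closable}.
\end{proof}

\section{Non-Microstates Dimension and Semicircular Perturbations.}

Here is the main result. Its proof is completed in Section~\ref{sec:example}.

\begin{theorem}\label{thm:main}
Let $1\le\rho_1\le\rho_2\le\rho_3$, where $\rho_1$ is real and $\rho_2,\rho_3$
are integers. Let $n=\rho_3+4$ and $\varepsilon>0$. There is a self-adjoint
$n$-tuple $X$, generating a Connes-embeddable $\mathrm{II}_1$ factor, such
that:
\begin{enumerate}
\item[(a)] $\delta_0(X)$ and $\dim H_0(X)$ lie in $[1,1+\varepsilon)$;
\item[(b)] $|\delta^*(X)-\rho_1|<\varepsilon$,
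$\ |\delta^\star(X)-\rho_2|<\varepsilon$ and $|\Delta(X)-\rho_3|<\varepsilon$;
\item[(c)] for some $\lambda>0$, both $\delta^*$ and $\delta^\star$ of
$(X_1,\dots,X_5,\lambda X_6,\dots,\lambda X_n)$ are less than $1+\varepsilon$.
\end{enumerate}
\end{theorem}

\subsection{Dimension as an error of approximation.}

Let $S=(S_1,\dots,S_n)$ be a standard free semicircular family, free from $M$.
Let $E_r$ be the conditional expectation onto $W^*(X+rS)$, and put
\[
D_j(r)=\|S_j-E_rS_j\|_2^2=r^{-2}\|X_j-E_rX_j\|_2^2\in[0,1],
\qquad D=\sum_jD_j.
\]
The conjugate variables of $X+rS$ are $r^{-1}E_rS_j$ \cite{V5}, so
$r^2\Phi^*(X+rS)=n-D(r)$. By definition,
\[
\delta^\star=n-\liminf_{r\to0}r^2\Phi^*(X+rS),\qquad
\delta^*=n+\limsup_{r\to0}\frac{\chi^*(X+rS)}{|\log r|},
\]
and $\chi^*(X+rS)=\chi^*(X+S)-\int_r^1s\,\Phi^*(X+sS)\,ds$. Therefore
\begin{equation}\label{eq:D}
\delta^\star(X)=\limsup_{r\to0}D(r),\qquad
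\delta^*(X)=\limsup_{r\to0}\frac1{|\log r|}\int_r^1D(s)\,\frac{ds}s .
\end{equation}

\subsection{Integration by parts.}

Let $(C_\sigma)$ be a finite list, free from $M$, consisting either of a
standard free semicircular family, or of a standard free circular family
together with its adjoints. Let $z_\sigma\in M$, with $z_{\sigma'}=z_\sigma^*$
whenever $C_{\sigma'}=C_\sigma^*$. Write $\mathcal P_t$ for the space of
polynomials of degree at most $t$ in the elements $z_\sigma+C_\sigma$. Put
$\mathcal P=\bigcup_t\mathcal P_t$, and let $E$ be the conditional expectation
onto $W^*(\mathcal P)$.

We use the Fock space description \cite{S99}
\[
L^2(M*W^*(C))=\bigoplus_{k\ge0}\mathcal H_k,\qquad
\mathcal H_k=L^2(M)\otimes\bigl(\mathcal K\otimes L^2(M)\bigr)^{\otimes k},
\]
where $\mathcal K$ has the $C_\sigma$ as an orthonormal basis. For $a,b\in M$,
the element $aC_\sigma b$ corresponds to $a\otimes C_\sigma\otimes b$. Let
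$\partial_\sigma$ be the difference quotient with respect to $C_\sigma$; it
vanishes on $M$ and on the other members of the list. Writing left
multiplication by each $C_{\sigma'}$ as creation plus annihilation, one sees
that $\partial_\sigma$ cuts a tensor at each occurrence of $C_\sigma$. That is,
\begin{equation}\label{eq:fock}
\langle Q,\xi\otimes C_\sigma\otimes\zeta\rangle
=\langle\partial_\sigma Q,\xi\otimes\zeta\rangle
\end{equation}
for $Q\in M\langle C\rangle$ and $\xi,\zeta$ in the algebraic direct sum
$\mathcal F$ of the $\mathcal H_k$.

Let $A\subset M$ be a unital $*$-subalgebra. We say that a derivation
$\nabla:A\to A\otimes A$ \emph{represents} $g\in A$ if
$(\tau\otimes\tau)\nabla x=\tau(g^*x)$ for all $x\in A$. The following facts
are of a standard kind (cf.\ \cite{V5,Sq}).

\begin{lemma}\label{lem:parts}
Suppose that $\nabla$ represents $g$.
\begin{enumerate}
\item[(a)] If $A'$ is a $*$-algebra free from $A$, then the extension of
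$\nabla$ to $A*A'$ that vanishes on $A'$ also represents $g$.
\item[(b)] If $z_\sigma\in A$ and
$\nabla z_\sigma=\sum_ia_{\sigma i}\otimes b_{\sigma i}$, then
$g-\sum_{\sigma,i}a_{\sigma i}^*C_\sigma b_{\sigma i}^*$ is orthogonal to
$\mathcal P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x=x_1\cdots x_k$ be an alternating product of centered elements, at
least one of which is in $A'$. Then $\tau(g^*x)=0$. Each term of
$(\tau\otimes\tau)\nabla x$ has the form
$\tau(x_1\cdots x_{i-1}a)\,\tau(bx_{i+1}\cdots x_k)$ with $x_i,a,b\in A$. By
freeness, the first factor vanishes if $i>1$ and the second if $i<k$.

(b) Apply (a) to $A'=\C\langle C\rangle$. For $Q\in\mathcal P$, the chain rule
gives
$\langle Q,g\rangle=\sum\langle\partial_\sigma Q,a_{\sigma i}^*\otimes b_{\sigma i}^*\rangle$.
Now use (\ref{eq:fock}).
\end{proof}

To iterate this identity, we define seminorms on $\mathcal F$ by
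\[
|\xi|_t=\inf\Bigl\{\sum_k\|\xi'_k\|_2:\ \xi'=(\xi'_k)\in\mathcal F,\
\xi'-\xi\perp\mathcal P_t\Bigr\},\qquad |\xi|=\sup_t|\xi|_t .
\]
Then $\|E\xi\|_2\le|\xi|$. For $a\in M$ we have $|a|\le\|a\|_2$, and $|a|_0=0$
if $\tau(a)=0$. The norm $\sum_k\|\xi_k\|_2$ is submultiplicative under
concatenation, and
$\partial_\sigma\mathcal P_t\subset\mathcal P_{t-1}\otimes\mathcal P_{t-1}$. So
(\ref{eq:fock}) gives
\begin{equation}\label{eq:mult}
|aC_\sigma b|_t\le|a|_{t-1}\,|b|_{t-1}\qquad(a,b\in M,\ t\ge1).
\end{equation}

\section{An Estimate for Free Groups.}\label{sec:free}

Fix positive integers $J,L,\ell,m$. Let $\Lambda_0$ be the free group on the
set $\mathcal Y$ of $4J$ letters $a_i,b_i,c_i,d_i$, $1\le i\le J$. Let
$\Gamma\subset\Lambda_0$ be generated by the $J^2$ words
\[
v_{ij}=a_ib_jc_id_j .
\]
Given disjoint $m$-element sets $I_s$ of these words, put
$W_s=m^{-1/2}\sum_{v\in I_s}v$.

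We next factor each letter in $L$ independent ways. Let $\Lambda$ be the free
group on $\mathcal Y$ together with new generators $w_{y,\mu,\nu}$, where
$y\in\mathcal Y$, $1\le\mu\le L$ and $1\le\nu\le2\ell$. Set $w_{y,\mu,0}=1$ and
$w_{y,\mu,2\ell+1}=y$. We call the elements
\[
x_{y,\mu,\nu}=w_{y,\mu,\nu-1}^{-1}w_{y,\mu,\nu},\qquad1\le\nu\le2\ell+1,
\]
the \emph{keys}. Thus $x_{y,\mu,1}\cdots x_{y,\mu,2\ell+1}=y$.

Let $C_x$ (one for each key) and $C_s$ form a standard free circular family,
free from $L(\Lambda)$. Although the $W_s$ are polynomials in the keys, the
next result says that small multiples of the keys do not help to separate $W_s$
from $C_s$.

\begin{proposition}\label{prop:hard}
Let $0<\eta\le1/4$, $\gamma\ge1$ and $0<\gamma_s\le\gamma$. Put
$\kappa=L(4\eta)^\ell$, and assume that $2^{11}J^5\gamma\kappa\le1$. Let $E$ be
the conditional expectation onto the von Neumann algebra generated by all the
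elements $\eta x+C_x$ and $\gamma_sW_s+C_s$. Then
\[
\|EC_s\|_2\le2/\gamma_s+m^{-1/2}\qquad\text{for every }s.
\]
\end{proposition}

We first separate the cosets of $\Gamma$ in the Cayley tree of $\Lambda_0$,
whose edges are the pairs $(h,hy)$, $y\in\mathcal Y$. An edge is \emph{cut} by
a function if the function takes different values at its two ends.

\begin{lemma}\label{lem:cut}
For every $g\in\Lambda_0\setminus\Gamma$ there is a function
$f:\Lambda_0\to\{0,1\}$, equal to $0$ on $\Gamma$ and to $1$ on $g\Gamma$,
which cuts at most $16J^2$ edges.
\end{lemma}

\begin{proof}
Consider the graph $\mathcal G$ with vertices
$o,\mathsf A_i,\mathsf B_{ij},\mathsf C_j$ and edges
\[
o\xrightarrow{a_i}\mathsf A_i\xrightarrow{b_j}\mathsf B_{ij}
\xrightarrow{c_i}\mathsf C_j\xrightarrow{d_j}o .
\]
No vertex has two incoming, or two outgoing, edges with the same label, and the
loops at $o$ spell the elements of $\Gamma$. Hence $\mathcal G$ is the
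Stallings graph of $\Gamma$ \cite{St}. It is the quotient by $\Gamma$ of a
subtree $\mathcal T\supset\Gamma$ of the Cayley tree. If $\mathcal T$ and
$g\mathcal T$ are disjoint, it suffices to cut one edge between them.

Otherwise, let $\mathcal I=\mathcal T\cap g\mathcal T$. Since $g\notin\Gamma$,
an edge $e$ of $\mathcal I$ gives two distinct edges of $\mathcal G$ with the
same label, namely the images of $e$ and $g^{-1}e$. This label must be some
$b_j$ or $c_i$. Two distinct $b_j$-edges end at $\mathsf B_{ij}$ and
$\mathsf B_{i'j}$, where no other label is shared. Two distinct $c_i$-edges
begin at $\mathsf B_{ij}$ and $\mathsf B_{ij'}$, where again no other label is
shared. So every edge of the tree $\mathcal I$ has a leaf as an endpoint. Thus
$\mathcal I$ is a point or a star, with at most $J+1$ vertices.

Each component of the complement of $\mathcal I$ meets at most one of
$\mathcal T$ and $g\mathcal T$. Let $f=1$ on $\mathcal I\cap g\Gamma$ and on
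the components that meet $g\mathcal T$, and let $f=0$ elsewhere. Every cut edge
touches $\mathcal I$, so there are at most $8J(J+1)\le16J^2$ of them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
We use the seminorms of the preceding section. The $z_\sigma$ are the elements
$\eta x$ and $\gamma_sW_s$, and their adjoints. Note that $|g|\le1$ for all
$g\in\Lambda$.

\medskip\noindent\emph{Step 1: the keys.}
Fix $y$ and $\mu$, and drop them from the notation. We claim that
\begin{equation}\label{eq:middle}
|hw_\ell|,\ |hw_{\ell+1}|\le(4\eta)^\ell\qquad(h\in\Lambda_0).
\end{equation}
For $1\le\nu\le2\ell$, define a derivation on $\C\Lambda$ by
$\nabla w_\nu=h^{-1}\otimes1$, with $\nabla=0$ on the other free generators.
The coefficient of $1\otimes1$ in the derivative of a reduced word is $1$ if
the word is $hw_\nu$, and $0$ otherwise. So $\nabla$ represents $hw_\nu$.

Among the $z_\sigma$, only $\eta x_\nu^{\pm1}$ and $\eta x_{\nu+1}^{\pm1}$ have
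non-zero derivatives. Each derivative is $\pm\eta$ times a tensor product of
two group elements. The inverses of the four left factors are $hw_{\nu-1}$,
$hw_\nu$, $hw_\nu$ and $hw_{\nu+1}$. By Lemma~\ref{lem:parts}(b) and
(\ref{eq:mult}),
\[
|hw_\nu|\le\eta\bigl(|hw_{\nu-1}|+2|hw_\nu|+|hw_{\nu+1}|\bigr).
\]
Induction on $i$ gives $|hw_\nu|\le(4\eta)^i$ for $i\le\nu\le2\ell+1-i$, which
proves (\ref{eq:middle}).

\medskip\noindent\emph{Step 2: derivations from cuts.}
Let $g\in\Lambda_0$. Suppose that $f:\Lambda_0\to\{0,1\}$ cuts $B<\infty$
edges, and that $f(1)=0$ and $f(g)=1$. The formula
\begin{equation}\label{eq:nabla}
\nabla v=\sum_{h\in\Lambda_0}\bigl(f(hv)-f(h)\bigr)\,h^{-1}\otimes g^{-1}hv,
\qquad v\in\Lambda_0,
\end{equation}
defines a derivation of $\C\Lambda_0$ representing $g$. The keys with
$\nu\ne\ell+1$ freely generate a group $F$ with $\Lambda=\Lambda_0*F$. Extend
$\nabla$ by zero on $F$. By Lemma~\ref{lem:parts}(a) it still represents $g$,
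so we may apply Lemma~\ref{lem:parts}(b). There are two kinds of terms.

The first kind comes from the keys $x_{\ell+1}=w_\ell^{-1}\,y\,(y^{-1}w_{\ell+1})$
and their inverses. Here $w_\ell$ and $y^{-1}w_{\ell+1}$ lie in $F$. The
derivatives $\nabla y$, $y\in\mathcal Y$, have $B$ terms in all, so there are
$2LB$ terms of this kind. In each, the inverse of the left factor belongs to
$\Lambda_0w_\ell\cup\Lambda_0w_{\ell+1}$. By (\ref{eq:mult}) and
(\ref{eq:middle}), their total seminorm is at most
$2LB\eta(4\eta)^\ell\le B\kappa$.

The second kind comes from the words $v_{ij}^{\pm1}$. A given edge lies on
exactly $J$ of the paths from $h$ to $hv_{ij}$, as $h,i,j$ vary. So there are
at most $2JB$ terms of this kind, each with a coefficient of modulus at most
$\gamma$.

\medskip\noindent\emph{Step 3: elements outside $\Gamma$.}
Put $A_t=\sup\{|g|_t:g\in\Lambda_0\setminus\Gamma\}$, so that $A_0=0$. Given
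$g\notin\Gamma$, take $f$ from Lemma~\ref{lem:cut}. For $v\in\Gamma$, both
factors of each non-zero term of (\ref{eq:nabla}) lie outside $\Gamma$. Indeed,
if $h\in\Gamma$ then $f(h)=f(hv)=0$, and if $g^{-1}hv\in\Gamma$ then
$f(h)=f(hv)=1$. Step 2 and (\ref{eq:mult}) now give
\[
A_t\le16J^2\bigl(\kappa+2J\gamma A_{t-1}^2\bigr).
\]
Our assumption on $\kappa$ says that $2J\gamma(32J^2\kappa)^2\le\kappa$. By
induction,
\begin{equation}\label{eq:A}
A_t\le32J^2\kappa\quad\text{and}\quad2J\gamma A_t^2\le\kappa
\qquad\text{for all }t.
\end{equation}

\medskip\noindent\emph{Step 4: the generators of $\Gamma$.}
Apply Step 2 to $g=v=v_{ij}\in I_s$, with the function $f$ that cuts only the
edge $(a_ib_j,a_ib_jc_i)$. Then $\nabla v=1\otimes1$ and
$\nabla v^{-1}=-v^{-1}\otimes v^{-1}$. The only other words with non-zero
derivative are the $v_{ij'}^{\pm1}$ with $j'\neq j$, and
\[
\nabla v_{ij'}=a_ib_{j'}b_j^{-1}a_i^{-1}\otimes d_j^{-1}d_{j'} .
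\]
Neither factor can be read along a loop at $o$ in $\mathcal G$, so both lie
outside $\Gamma$. The same is then true for
$\nabla v_{ij'}^{-1}=-v_{ij'}^{-1}(\nabla v_{ij'})v_{ij'}^{-1}$. By Step 2 with
$B=1$, and (\ref{eq:A}),
\[
\bigl\|E\bigl(v-\gamma_sm^{-1/2}(C_s-vC_s^*v)\bigr)\bigr\|_2\le2\kappa .
\]
Sum over $v\in I_s$ and divide by $\gamma_sm^{1/2}$. The elements $vC_s^*v$ are
orthonormal and $\|W_s\|_2=1$, so
\[
\|EC_s\|_2\le\gamma_s^{-1}+m^{-1/2}+2\kappa m^{1/2}\gamma_s^{-1}.
\]
Finally, $2\kappa m^{1/2}\le2\kappa J\le1$.
\end{proof}

\section{The Examples.}\label{sec:example}

We place one copy of the system of Section~\ref{sec:free} at each scale $q^k$.
Its keys are stored in a small corner of $X_5$, and its elements $W_s$ fill
matrices that are added to $X_6,\dots,X_n$. The relative size of these two
groups of variables decides which of them emerges first from the perturbation
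$rS$.

Below, $K$ denotes an absolute constant, which is enlarged finitely many times.
We fix $q>0$ with $Kq\le1/2$ for its final value; in particular $q\le1/2$. The
integer $k_0\ge n$ is always assumed to be sufficiently large.

\subsection{The construction.}

Let $\mathcal R=\bigl(\bigotimes_{\mathbb Z}M_2(\C)\bigr)\rtimes\mathbb Z$,
the hyperfinite $\mathrm{II}_1$ factor. Let $u$ implement the shift, and let
$e$ be the matrix unit $e_{12}$ at site $0$. Put
\[
(X_1,X_2,X_3,X_4)=(\Re u,\ \Im u,\ \Re e,\ \Im e).
\]
The sites $0,\dots,4k-1$ generate a matrix algebra $\mathcal D_k$ of size
$N=16^k$. Each of its standard matrix units $e_{\alpha\beta}$ is a word of
length at most $16k$ in $u,u^*,e,e^*$. The projections
$p_k=e_{11}^{\otimes(k-1)}\otimes e_{22}$, on the sites $0,\dots,k-1$, are
mutually orthogonal. For $k\ge k_0$ they lie under
$p=e_{11}^{\otimes(k_0-1)}$. Each $p_k$ is a sum of $8^k$ diagonal matrix units
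of $\mathcal D_k$.

For $k\ge k_0$, let $\Lambda^{(k)}$ be the group $\Lambda$ of
Section~\ref{sec:free} with
\[
J=kN,\qquad L=2^k,\qquad\ell=m=k .
\]
Let $M$ be the free product, with amalgamation over $\mathcal R$, of the
algebras
$M_k=\mathcal R*_{\mathcal D_k}\bigl(\mathcal D_k\otimes L(\Lambda^{(k)})\bigr)$,
$k\ge k_0$. If $B_k$ is generated by the $M_i$ with $i\ne k$, then
\begin{equation}\label{eq:M}
M=B_k*_{\mathcal D_k}\bigl(\mathcal D_k\otimes L(\Lambda^{(k)})\bigr)
=\mathcal D_k\otimes\bigl((\mathcal D_k'\cap B_k)*L(\Lambda^{(k)})\bigr).
\end{equation}
Thus $M$ is a $\mathrm{II}_1$ factor. Adding the $M_k$ one at a time shows that
it is Connes-embeddable, since free products preserve this property \cite{Vi}.

Once $k$ is fixed, we write elements $Z$ of $M*W^*(S)$ as matrices:
\[
Z=N^{-1/2}\sum_{\alpha,\beta}e_{\alpha\beta}Z_{\alpha\beta},\qquad
Z_{\alpha\beta}=N^{1/2}\sum_\omega e_{\omega\alpha}Ze_{\beta\omega}\in\mathcal D_k',
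\qquad\|Z\|_2^2=N^{-2}\sum_{\alpha,\beta}\|Z_{\alpha\beta}\|_2^2 .
\]
The entries $(S_j)_{\alpha\beta}$ are standard circular for $\alpha<\beta$ and
standard semicircular for $\alpha=\beta$. They are free from one another and
from $\mathcal D_k'\cap M$ \cite{Vc}.

There are $4k(2k+1)32^k$ keys in $\Lambda^{(k)}$, and this is less than
$\binom{8^k}2$. So we can give each key its own position $(\alpha,\beta)$, with
$\alpha<\beta$ and $e_{\alpha\alpha},e_{\beta\beta}\le p_k$. Let $h_k$ be the
self-adjoint matrix having each key in its position, and zeros elsewhere on and
above the diagonal. Then $h_k=p_kh_kp_k$.

Since $J^2\ge nk\binom N2$, we can choose disjoint sets $I_s$ indexed by the
triples $s=(j,\alpha,\beta)$ with $6\le j\le n$ and $\alpha<\beta$. Let
$V_{k,j}$ be the self-adjoint matrix with zero diagonal and with entries
$W_{(j,\alpha,\beta)}$ above it. We have $\|V_{k,j}\|_2\le1$ and
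$\|h_k\|,\|V_{k,j}\|\le K^k$.

Given an infinite set $\Omega\subset\{k_0,k_0+1,\dots\}$, a number $R\ge1$ and
weights $0<\lambda_j\le R$, put
\[
X_5=\sum_{k\ge k_0}q^kh_k,\qquad
X_j=\lambda_j\sum_{k\in\Omega}q^kV_{k,j}\quad(6\le j\le n).
\]
The series converge in norm, with $\|X_5\|\le2^{1-k_0}$ and
$\|X_j\|\le2^{1-k_0}R$. Since $p_kX_5p_k=q^kh_k$, every key is a polynomial in
$X_1,\dots,X_5$. Hence these five variables generate $M$.

\subsection{The first five variables.}

\begin{lemma}\label{lem:five}
(a) We have $\Delta(X)\le n-4+4^{1-k_0}$ and
$\limsup_{r\to0}\sum_{j\le5}D_j(r)\le1+4^{1-k_0}$.

(b) Given $R$ and $\varepsilon'>0$, we have
$\liminf_{r\to0}\sum_{j\le5}D_j(r)\ge1-\varepsilon'$ once $k_0$ is large
enough, independently of $\Omega$ and of the weights.
\end{lemma}

\begin{proof}
(a) Fix $k\ge k_0$. A derivation from $\C\langle X_1,\dots,X_5\rangle$ to $HS$
is the sum of an inner derivation and a derivation $\partial$ that vanishes on
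$\mathcal D_k$. The inner ones form a module of dimension at most $1$. The
derivation $\partial$ is determined by $\partial u$ and $\partial X_5$.

The element $\partial X_5=p(\partial X_5)p$ ranges in a module of dimension
$\tau(p)^2=4^{1-k_0}$. The element $u^*\partial u$ commutes with the matrix
algebra on the sites $0,\dots,4k-2$, because that algebra and its shift both
lie in $\mathcal D_k$. So it ranges in a module of dimension $4^{1-4k}$.
Letting $k\to\infty$, we find that these derivations form a module of dimension
at most $1+4^{1-k_0}$.

This bounds $\Delta(X_1,\dots,X_5)$, and each further variable adds at most $1$
to the bound. Discarding $X_6,\dots,X_n$ can only increase $D_1,\dots,D_5$, so
the second assertion follows from (\ref{eq:chain}) and (\ref{eq:D}).

(b) This is the argument of \cite{Sq}. For $\xi\in\mathcal R\otimes\mathcal R$,
the inner derivation $[\,\cdot\,,\xi]$ of $M$ represents some $g$. Let
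$\mathbf 1_i$ be the tuple with $1\otimes1$ in place $i$ and zeros elsewhere.
Lemma~\ref{lem:parts}(b), applied to $z_j=X_j/r$ and the derivation
$r[\,\cdot\,,\xi]$, gives
\[
\|E_rS_i\|_2\le\bigl\|([X_j,\xi])_{j\le n}-\mathbf 1_i\bigr\|_2+r\|g\|_2 .
\]
Since $\mathcal R$ is diffuse, the closure of the set of tuples
$([X_j,\xi])_{j\le4}$ has dimension $1$ over
$\mathcal R\bar\otimes\mathcal R^o$. The squared distances from
$\mathbf 1_1,\dots,\mathbf 1_4$ to this module therefore sum to $3$. Choose
$\xi_1,\dots,\xi_4$ that nearly realize these distances. For $j\ge5$ we have
$\|[X_j,\xi_i]\|_2\le2^{2-k_0}R\|\xi_i\|_2$, which tends to $0$ as
$k_0\to\infty$. Thus $\limsup_{r\to0}\sum_{i\le4}\|E_rS_i\|_2^2\le3+\varepsilon'$
for large $k_0$.
\end{proof}

\subsection{The remaining variables.}

Put $\eta_0=2^{-24}$. For small $r>0$, let $k(r)$ be the integer with
$q\eta_0<q^{k(r)}/r\le\eta_0$.

\begin{lemma}\label{lem:lower}
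For $j\ge6$,
\[
\liminf_{r\to0,\ k(r)\in\Omega}D_j(r)\ge1-\Bigl(\frac2{q\eta_0\lambda_j}\Bigr)^2 .
\]
\end{lemma}

\begin{proof}
Let $k=k(r)\in\Omega$ and $\eta=q^k/r$. For $s=(j,\alpha,\beta)$, put
$\gamma_s=\lambda_j\eta$ and $C_s=(S_j)_{\alpha\beta}$. For a key $x$ of
$\Lambda^{(k)}$, let $C_x$ be the entry of $S_5$ in the position of $x$. With
$\gamma=R$ we have
\[
2^{11}J^5\gamma\kappa\le2^{11}Rk^52^{20k}\,2^k\,2^{-22k}=2^{11}Rk^52^{-k},
\]
so Proposition~\ref{prop:hard} applies when $r$ is small.

Let $\mathcal N_0$ be generated by the elements $\eta x+C_x$ and
$\gamma_sW_s+C_s$. Let $\mathcal Q$ be generated by $\mathcal D_k'\cap B_k$ and
by all entries of $S_1,\dots,S_n$ other than the $C_x$, the $C_s$ and their
adjoints. By (\ref{eq:M}), $\mathcal Q$ is free from
$W^*(\Lambda^{(k)},C_x,C_s)$. The terms of index $i\ne k$ in the series for
$X_5,\dots,X_n$ lie in $B_k$. Hence
\[
W^*(X+rS)\subset\mathcal N:=\mathcal D_k\otimes(\mathcal Q*\mathcal N_0).
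\]
The conditional expectation onto $\mathcal N$ acts entrywise, and by freeness
it sends $C_s$ to $E_{\mathcal N_0}C_s$. Therefore
\[
1-D_j(r)=\|E_rS_j\|_2^2\le\|E_{\mathcal N}S_j\|_2^2
\le\frac1N+\Bigl(\frac2{\lambda_j\eta}+k^{-1/2}\Bigr)^2 .
\]
Since $\eta>q\eta_0$ and $k\to\infty$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:upper}
For $j\ge6$ and $0<r\le1$,
\[
D_j(r)^{1/2}\le\lambda_j\bigl(10(4/5)^{k_0}+\theta(r)\bigr),
\qquad\text{where}\quad
\theta(r)=\frac1r\sum_{k\in\Omega,\ q^k<4r}q^k\le8 .
\]
\end{lemma}

\begin{proof}
Fix $k\ge k_0$ with $\eta=q^k/r\ge4$, and write $V=V_{k,j}$. We shall show that
\begin{equation}\label{eq:layer}
\|V-E_rV\|_2\le(4/5)^k\eta^{-1}+K^kr .
\end{equation}
This suffices. Indeed, multiplying (\ref{eq:layer}) by $q^k/r$ gives a bound of
$(4/5)^k+(Kq)^k\le2(4/5)^k$, and for the terms with $q^k<4r$ we use
$\|V_{k,j}\|_2\le1$.

We first approximate $V$ using the exact matrix units of $\mathcal D_k$. Let
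$H=X_5+rS_5$. If $(\alpha,\beta)$ is the position of a key $x$, then
\[
\tilde x:=q^{-k}H_{\alpha\beta}=x+\eta^{-1}C_x ,
\]
because $p_kh_i=0$ for $i\ne k$. For a letter $y$, put
\[
\tilde y=L^{-1}\sum_\mu\tilde x_{y,\mu,1}\cdots\tilde x_{y,\mu,2k+1}.
\]
Define $\tilde v$, $\tilde W_s$ and $\tilde V$ by substituting $\tilde y$ for
$y$ in $v$, $W_s$ and $V$.

Consider products $g_0C_{x_1}g_1\cdots C_{x_i}g_i$ with
$g_0,\dots,g_i\in\Lambda^{(k)}$. They are unit vectors, and products with
different sequences $(x_1,\dots,x_i)$ are orthogonal. Expanding $\tilde y$ in
such products, and using $\eta\ge4$, we get
\[
\varsigma^2:=\|\tilde y-y\|_2^2=L^{-1}\bigl((1+\eta^{-2})^{2k+1}-1\bigr)
\le(2k+1)(0.57)^k\eta^{-2}\le1 .
\]
The four letters of a word $v\in I_s$ are distinct, so in the same way
$\|\tilde v-v\|_2^2=(1+\varsigma^2)^4-1\le15\varsigma^2$. Hence
$\|\tilde W_s-W_s\|_2\le(15k)^{1/2}\varsigma$. As $0.57<(4/5)^2$ and $k_0$ is
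large,
\begin{equation}\label{eq:ideal}
\|\tilde V-V\|_2\le(4/5)^k\eta^{-1}.
\end{equation}

It remains to approximate $\tilde V$ from within $W^*(X+rS)$. In the word for
$e_{\alpha\beta}$, replace $u$ by $u+r(S_1+iS_2)$ and $e$ by $e+r(S_3+iS_4)$.
This gives $e_{\alpha\beta}^\sharp\in W^*(X+rS)$ with
$\|e^\sharp_{\alpha\beta}-e_{\alpha\beta}\|\le K^kr$. Put
\[
x^\sharp=q^{-k}N^{1/2}\sum_\omega e^\sharp_{\omega\alpha}He^\sharp_{\beta\omega}.
\]
We have $\|H\|\le3$. Since $e_{\alpha\alpha},e_{\beta\beta}\le p_k$, both
$\|e_{\omega\alpha}H\|$ and $\|He_{\beta\omega}\|$ are at most
$q^k\|h_k\|+2r\le K^kq^k$. Expanding to first and second order in the errors
$e^\sharp_{\omega\alpha}-e_{\omega\alpha}$ and
$e^\sharp_{\beta\omega}-e_{\beta\omega}$, and enlarging $K$, we obtain
\[
\|x^\sharp-\tilde x\|\le K^k(r+q^{-k}r^2)\le2K^kr\le1 .
\]

Now $\tilde V$ is a sum of at most $K^k$ products, with coefficients bounded by
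$1$. Each product has at most $8k+5$ factors, which are matrix units or
elements $\tilde x,\tilde x^*$, and so have norm at most $3/2$. Replace every
factor by its approximation. After a last enlargement of $K$, this changes
$\tilde V$ by at most $K^kr$ in norm. Together with (\ref{eq:ideal}), this
proves (\ref{eq:layer}).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}.}

Choose $\vartheta\in[0,1]$ with $\rho_1=1+\vartheta(\rho_2-1)$, and let
\[
\Omega=\{k\ge k_0:\ i^2\le k\le i^2+2\vartheta i\text{ for some integer }i\ge1\}.
\]
This set is infinite. It has density $\vartheta$, and so does each of its
bounded neighborhoods in $\mathbb N$. Put $\varepsilon'=\varepsilon/2n$. Choose
$R$ so large that $(2/q\eta_0R)^2$ and $(18/R)^2$ are less than $\varepsilon'$.
Then choose $k_0$ so large that Lemma~\ref{lem:five}(b) holds, and that
$4^{1-k_0}$ and $100R^2(4/5)^{2k_0}$ are less than $\varepsilon'$. The lemmas
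give the following three facts.

\begin{enumerate}
\item[(i)] All limit points of $\sum_{j\le5}D_j(r)$ as $r\to0$ are within
$\varepsilon'$ of $1$.
\item[(ii)] If $\lambda_j\le1/R$, then $D_j(r)\le\varepsilon'$ for all $r\le1$.
\item[(iii)] If $\lambda_j=R$, then $D_j(r)\ge1-\varepsilon'$ for all small $r$
with $k(r)\in\Omega$. Also, $D_j(r)\le\varepsilon'$ whenever
$\dist(k(r),\Omega)$ exceeds a suitable constant.
\end{enumerate}
For the last assertion, note that $\theta(r)\to0$ as
$\dist(k(r),\Omega)\to\infty$. The intervals on which $k(r)$ is constant have
equal logarithmic length. So in case (iii), all limit points of the logarithmic
averages of $D_j$ are within $\varepsilon'$ of $\vartheta$.

Let $X$ be the tuple in which $\rho_2-1$ of the $\rho_3-1$ weights are equal to
$R$, and the others to $1/R$. By (\ref{eq:D}), $\delta^*(X)$ is within
$\varepsilon$ of $1+\vartheta(\rho_2-1)=\rho_1$, and $\delta^\star(X)$ is
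within $\varepsilon$ of $\rho_2$.

Let $X^+$ be the rescaling of $X$ in which all weights equal $R$. By (i) and
(iii),
\[
\Delta(X)=\Delta(X^+)\ge\delta^\star(X^+)>\rho_3-\varepsilon .
\]
Lemma~\ref{lem:five}(a) gives $\Delta(X)<\rho_3+\varepsilon$. This proves (b).

Let $X^-$ be obtained by multiplying $X_6,\dots,X_n$ by $\lambda=R^{-2}$. By
(i) and (ii), $\delta^*(X^-)\le\delta^\star(X^-)<1+\varepsilon$, which is (c).

Finally, $\delta_0$ depends only on the generated algebra \cite{Vi}, and
$\delta_0\le\delta^*$ because $\chi\le\chi^*$ \cite{BCG}. Thus
$\delta_0(X)=\delta_0(X^-)<1+\varepsilon$. Likewise
$\dim H_0(X)=\dim H_0(X^-)<1+\varepsilon$ by (\ref{eq:chain}). Since $M$ is
diffuse, inner derivations give $\dim H_0\ge1$. Since $M$ is also
Connes-embeddable, $\delta_0(X)\ge1$ by \cite{Ju}. This proves (a).\qed

\section{Remarks on Semi-Continuity, and Two Questions.}

It is asked in \cite{Sh} whether free entropy dimension is lower
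semi-continuous along tuples that all generate the same von Neumann algebra. As
explained there, a positive answer would distinguish the free group factors, so
the answer is negative by \cite{O1}. For $\delta^*$, $\delta^\star$ and
$\Delta$, our construction gives a direct counterexample, with convergence in
norm.

Take $X$ as in Theorem~\ref{thm:main}, with $\rho_1=\rho_2=\rho_3\ge2$ and
$\varepsilon<1/2$. Keep $X_1,\dots,X_5$, and truncate the series defining
$X_6,\dots,X_n$. The truncated tuples generate $M$ and converge to $X$ in norm.
Their entries are polynomials in $X_1,\dots,X_5$. By the proof of
Lemma~\ref{lem:five}(a), they have
$\delta^*\le\delta^\star\le\Delta<1+\varepsilon$. At the limit, all three
quantities exceed $n-4-\varepsilon$.

Our examples do not reach either endpoint of the range $[1,n]$, and we leave
the following open.

\begin{question}
(a) Can $\delta_0(X)=1<\delta^*(X)$? Can this happen for generators of the
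hyperfinite $\mathrm{II}_1$ factor?

(b) If $X$ is a Connes-embeddable $n$-tuple with $\delta^*(X)=n$, must
$\delta_0(X)=n$?
\end{question}

\end{document}
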